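\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ASL}{ASL}
\DeclareMathOperator{\Leb}{Leb}

\title[Affine invariant point processes]{Poisson and deterministic components of affine invariant point processes}
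\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study point processes on $\R^d$, $d\ge2$, whose law is invariant under $\ASL_d(\R)$. We prove, with no moment or mixing hypothesis, that conditionally on its tail such a process is the union of a homogeneous Poisson process and an independent thinning of a countable set. This set can be read off from the points in any half-space. In particular, the process is Poisson if its tail is trivial, and mixed Poisson if its correlation functions satisfy a bound $C^k$. We also show that the second component need not come from a quasicrystal: the local limit of the $d$-dimensional Farey points is invariant and mixing of all orders, is not Poisson, and meets no invariant cut-and-project set. This disproves two conjectures of Fr\k{a}czyk and Machado. A bracket polynomial gives a negative answer to their related question on $\Z^2$.
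\end{abstract}

\maketitle

\section{Introduction}

Point processes that are invariant under all affine maps of determinant one arise when a point set is viewed through a long thin window placed at random. They govern the Boltzmann--Grad limit of the Lorentz gas in crystals and quasicrystals \cite{MS10,MS14}, and Marklof has asked for their classification (see \cite[\S1.3]{FM}). Two families are standard. One consists of the Poisson processes. The other consists of the random cut-and-project sets, whose invariant laws were classified by R\"uhr, Smilansky and Weiss \cite{RSW}.

Fr\k{a}czyk and Machado \cite{FM} recently made two conjectures to the effect that every invariant process has a Poisson part and a quasicrystal part. We show that there is always a canonical splitting into a Poisson part and a structured part, but that both conjectures are false in every dimension $d\ge2$. The precise statements are in Section \ref{sec:results}. We begin with the example behind the negative answer.

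Consider the rational points $p/q\in\Q^d$ with $1\le q\le Q$. Centre this set at a uniformly random point of the unit cube and magnify it by $Q^{1+1/d}$. Marklof \cite{Mar} proved that the local statistics converge as $Q\to\infty$. We call the limit the \emph{Farey process}. In informal terms, we prove the following.

\begin{theorem}\label{thm:informal}
The Farey process is affine invariant and mixing of all orders under translations. It is not Poisson, and it shares no point with any stationary quasicrystal.
\end{theorem}

Mixing is therefore not what separates the Poisson process from the other invariant processes. Our main theorem shows that the relevant property is whether points can be predicted from far away.

\subsection{The setting}

Throughout, $d\ge2$ and $G=\ASL_d(\R)=\SL_d(\R)\ltimes\R^d$. We write $\Leb$ or $|\cdot|$ for Lebesgue measure, and $B_r$ for the ball of radius $r$ about $0$. A \emph{point process} is a random locally finite set $\Lambda\subset\R^d$. Its counting measure is
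\[
N=\sum_{x\in\Lambda}\delta_x,\qquad N(f)=\sum_{x\in\Lambda}f(x).
\]
We call $\Lambda$ \emph{invariant} if $g\Lambda$ has the law of $\Lambda$ for every $g\in G$, and \emph{ergodic} if this law is ergodic for $G$. We work on the canonical space of configurations and complete all $\sigma$-fields. A function $\Psi$ of $\Lambda$ is \emph{equivariant} if $\Psi(g\Lambda)=g\Psi(\Lambda)$ almost surely for each $g\in G$. The empty set counts as a Poisson process of intensity $0$.

The \emph{tail} of $\Lambda$ is the $\sigma$-field
\[
\cT=\bigcap_{r>0}\sigma(\Lambda\setminus B_r).
\]
For a $\sigma$-field $\mathcal G$, we denote by $\E[N\mid\mathcal G]$ the random measure obtained by averaging $N$ against a regular conditional law.

A \emph{cut-and-project set} is the projection to $\R^d$ of $\mathcal L\cap(\R^d\times W)$, where $\mathcal L$ is a translate of a lattice in some $\R^m=\R^d\times\R^{m-d}$ and $W$ is compact. The following are Conjectures 1.5 and 1.6 of \cite{FM}.

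\begin{conjecture}[Fr\k{a}czyk--Machado]\label{conj:A}
If an invariant point process $\Lambda$ is not Poisson, then it has an invariant coupling with an invariant random cut-and-project set $\mathcal S$ such that $\Lambda\cap\mathcal S\neq\emptyset$ almost surely.
\end{conjecture}

\begin{conjecture}[Fr\k{a}czyk--Machado]\label{conj:B}
An invariant point process that is weakly mixing under translations is Poisson.
\end{conjecture}

The process in Theorem \ref{thm:informal} has the following description, which we take as its definition.

\begin{example}\label{ex:farey}
Let $L\subset\R^d\times\R$ be a Haar-random lattice of covolume one, and let $L_{\rm prim}$ be the set of its primitive vectors. The Farey process is
\[
\Phi(L)=\{\,v/t:\ (v,t)\in L_{\rm prim},\ 0<t\le1\,\}.
\]
A slab is cut out of a lattice, as for a cut-and-project set, but the projection is central instead of linear.
\end{example}

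\subsection{The results}\label{sec:results}

Our main result applies to every invariant point process. Not even finite intensity is assumed.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be an invariant point process and let $M=\E[N\mid\cT]$.
\begin{enumerate}[(i)]
\item The random measure $M$ is equivariant. Almost surely it is locally finite and has the form
\begin{equation}\label{eq:M}
M=c\,\Leb+\sum_{x\in X}p(x)\,\delta_x,
\end{equation}
where $0\le c<\infty$, the set $X$ is countable, and $0<p(x)\le1$.
\item Conditionally on $\cT$, the set $\Lambda$ is distributed as the union of a Poisson process of intensity $c$ and an independent subset of $X$, which contains each $x\in X$ independently with probability $p(x)$.
\item For every half-space $H$, the measure $M$ is almost surely a measurable function of $\Lambda\cap H$, and also of its own restriction to $H$.
\end{enumerate}
\end{theorem}

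Conversely, the sampling in (ii) turns any invariant, locally finite random measure of the form \eqref{eq:M} into an invariant point process. Marklof's problem is thus reduced to the study of weighted sets $(X,p)$ that are deterministic in the sense of (iii).

The first two parts of the next statement are valid substitutes for Conjectures \ref{conj:B} and \ref{conj:A}. The third says that, given invariance, upper bounds for correlations already force Poisson statistics. Recall that the $k$th factorial moment measure $\alpha_k$ is the intensity of ordered $k$-tuples of distinct points of $\Lambda$.

\begin{corollary}\label{cor:main}
Let $\Lambda$ be an invariant point process.
\begin{enumerate}[(i)]
\item $\Lambda$ is Poisson if and only if its tail is trivial.
\item If $\Lambda$ is ergodic and not Poisson, then there is an equivariant point process $\mathcal S$ such that $\Lambda\cap\mathcal S$ is almost surely infinite and $\mathcal S$ is a function of $\Lambda\cap H$ for every half-space $H$.
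\item If there is $C>0$ with $\alpha_k\le C^k\Leb^{\otimes k}$ for all $k\ge1$, then $\Lambda$ is a mixture of homogeneous Poisson processes.
\end{enumerate}
\end{corollary}

Here is the precise form of Theorem \ref{thm:informal}.

\begin{theorem}\label{thm:farey}
The Farey process $\Phi$ is invariant, has intensity $1/((d+1)\zeta(d+1))$, and is mixing of all orders under translations. Almost surely:
\begin{enumerate}[(i)]
\item any $d+1$ points of $\Phi$ span a simplex whose volume is $0$ or at least $1/d!$;
\item the points of $\Phi$ are linearly independent over $\Q$.
\end{enumerate}
Consequently $\Phi$ is not Poisson, and $\Phi\cap\mathcal S=\emptyset$ almost surely in every translation-invariant coupling with a random cut-and-project set $\mathcal S$. Conjectures \ref{conj:A} and \ref{conj:B} are false for every $d\ge2$.
\end{theorem}

The conjectures were motivated by the analogous problem on $\Z^d$. Write $\T=\R/\Z$. Following \cite[Definition 1.1]{FM}, we call a random set $\Lambda'\subset\Z^d$ a \emph{polynomial process} if it arises as follows. Take a random polynomial map $P:\Z^d\to\T^m$ with translation-invariant law and a Borel function $f:\T^m\to[0,1]$. Given $P$, keep each $t\in\Z^d$ independently with probability $f(P(t))$.

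\begin{theorem}\label{thm:discrete}
For every $d\ge2$ there is an $\ASL_d(\Z)$-invariant random set $\Lambda\subset\Z^d$ such that
\[
\PP(0\in\Lambda\mathbin\triangle\Lambda')=\tfrac12
\]
for every polynomial process $\Lambda'$ and every translation-invariant coupling of the two.
\end{theorem}

Theorem 1.2 of \cite{FM} states that, for $d\ge3$, this probability can always be made arbitrarily small, and its authors expect the same for $d=2$. Theorem \ref{thm:discrete} shows that the expectation fails. It also shows that the statement for $d\ge3$, with polynomial processes understood as above, needs amending. Our example is a random Heisenberg nilsequence, so one should presumably allow nilmanifolds in place of tori. No result of \cite{FM} is used below.

\subsection{An overview of the proofs}

On $\Z^d$, Fr\k{a}czyk and Machado move a finite set of sites far apart by a shear and then apply multiple ergodic theorems. In $\R^d$ a shear also stretches the neighbourhood of each site, and Theorem \ref{thm:farey} shows that this is a real obstacle. We treat the last coordinate as time instead, and study the expected future given the past. There are three steps.

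First, a second moment estimate in thin ellipsoids shows that the density of $\Lambda$ is finite and that the pair correlation is constant. Identifying a moment measure through invariance is an idea of Siegel \cite{Sie}, developed by Veech \cite{Vee} and applied to pairs in affine lattices in \cite{Ath}. What has to be added here is that the moments are finite.

The second step is the main one. Shears force the covariance of the predicted future to be a \emph{positive} measure carried by pairs of points at equal height. Scaling then shows that a prediction made from a great distance is at least as good as one made from nearby. It cannot be better, so the two predictions agree.

Finally, a point process whose conditional intensity is known in advance has conditionally independent increments. This principle goes back to Watanabe \cite{Wat} and Jacod \cite{Jac}, and we include a short proof of the case we need.

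There is a close precedent in the theory of stationary line processes. Papangelou \cite{Pap} used conditional intensities to show that sufficiently regular line processes are Cox, and Kallenberg \cite{Kal} used lattices to show that some regularity is needed. Theorem \ref{thm:main} has no regularity hypothesis, and the lattice-like examples appear as its atomic part.

Section \ref{sec:examples} contains the proofs of Theorems \ref{thm:farey} and \ref{thm:discrete}, which are independent of the rest. The first two steps above occupy Section \ref{sec:moments}. Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in Section \ref{sec:proofs}. For standard facts on random measures, including the spatial ergodic theorem, we refer to \cite{DVJ}.

\section{Examples}\label{sec:examples}

\subsection{Farey points}

\begin{proof}[Proof of Theorem \ref{thm:farey}]
Distinct primitive vectors with $t>0$ give distinct points $v/t$. So for a bounded Borel set $B$, the points of $\Phi(L)\cap B$ correspond to the primitive vectors of $L$ in the bounded cone
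\[
\{(v,t):0<t\le1,\ v\in tB\},
\]
which has volume $|B|/(d+1)$. Hence $\Phi(L)$ is locally finite. Siegel's formula \cite{Sie} says that the mean number of primitive vectors in a set is its volume divided by $\zeta(d+1)$, and this gives the intensity.

To the affine map $g(x)=Ax+b$ in $G$ attach
\[
\widehat g=\begin{pmatrix}A&b\\0&1\end{pmatrix}\in\SL_{d+1}(\R).
\]
Since $\widehat g(v,t)=(Av+tb,t)$, we have $\Phi(\widehat gL)=g\Phi(L)$. Thus $\Phi$ is invariant. The action of $\SL_{d+1}(\R)$ on the space of lattices is mixing \cite{HM}, and in fact mixing of all orders \cite{Moz}. Translations form a closed subgroup of $\SL_{d+1}(\R)$, and mixing of all orders passes to factors. So $\Phi$ is mixing of all orders under translations.

For (i), the simplex with vertices $v_j/t_j$, $0\le j\le d$, has volume
\[
\frac{|\det((v_0,t_0),\dots,(v_d,t_d))|}{d!\;t_0\cdots t_d}.
\]
The numerator is an integer and $0<t_j\le1$. A Poisson process of positive intensity contains nondegenerate simplices of arbitrarily small volume, so $\Phi$ is not Poisson.

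For (ii), write $L=h\Z^{d+1}$ with $h$ in a fundamental domain, and let $a,b$ be the first and last rows of $h$. As $d+1\ge3$, the pair $(a,b)$ has an absolutely continuous law on $\R^{2(d+1)}$. The first coordinate of a rational relation among points of $\Phi$ reads
\begin{equation}\label{eq:relation}
\sum_{j=1}^k r_j\,\frac{a\cdot m_j}{b\cdot m_j}=0,
\end{equation}
where $r_j\in\Q\setminus\{0\}$ and the $m_j\in\Z^{d+1}$ are pairwise non-proportional. The left side is a rational function of $(a,b)$ with a pole along $b\cdot m_1=0$. It is therefore not identically zero, and \eqref{eq:relation} has probability zero. There are countably many possible relations, which proves (ii).

A cut-and-project set coming from $\R^m$ spans a $\Q$-vector space of dimension at most $m+1$. By (ii), almost surely $\Phi$ meets every cut-and-project set in finitely many points. In a translation-invariant coupling, $\Phi\cap\mathcal S$ is then a stationary finite random set. Such a set is almost surely empty, since otherwise its barycentre would have a translation-invariant law.
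\end{proof}

\subsection{Bracket polynomials}

Write $e(\theta)=e^{2\pi i\theta}$. The \emph{mean} of a sequence is its Ces\`aro limit. The next lemma belongs to the distribution theory of generalised polynomials \cite{BL}. We give a direct proof.

\begin{lemma}\label{lem:bracket}
Let $a_n=a_0+n\alpha$ and $b_n=b_0+n\beta$, where $1,\alpha,\beta$ are linearly independent over $\Q$. For every integer $k\ne0$ and every real polynomial $P$, the sequence $e(ka_n\lfloor b_n\rfloor+P(n))$ has mean zero.
\end{lemma}

\begin{proof}
After absorbing $ka_nb_n$ into $P$, the sequence is $A(n)=e(P(n)-ka_n\{b_n\})$. For $h\ge1$ we have $\{b_{n+h}\}=\{b_n\}+\{h\beta\}-\epsilon$, where $\epsilon\in\{0,1\}$ is determined by $h$ and $\{b_n\}$. Hence
\[
A(n+h)\overline{A(n)}=\sum_{\epsilon\in\{0,1\}}\varphi_{h,\epsilon}(b_n)\,
e\bigl(P(n+h)-P(n)-k\alpha(\{h\beta\}-\epsilon)n\bigr),
\]
with $\varphi_{h,\epsilon}$ Riemann integrable on $\T$. Approximate $\varphi_{h,\epsilon}$ by trigonometric polynomials and apply Weyl's theorem. The mean is zero unless, for some $\epsilon$ and some $j\in\Z$, all non-constant coefficients of
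\[
P(n+h)-P(n)-k\alpha(\{h\beta\}-\epsilon)n+j\beta n
\]
are rational. Call such an $h$ exceptional.

If an exceptional $h$ exists, then the coefficients of $P$ in degrees at least $3$ are rational. Let $p_2$ be the coefficient of $n^2$ in $P$. The linear term gives
\[
\frac{\lfloor h\beta\rfloor+\epsilon}{h}\,k\alpha\equiv k\alpha\beta-2p_2\pmod{\Q+\Q\beta}.
\]
Since $\alpha\notin\Q+\Q\beta$, the rational number $(\lfloor h\beta\rfloor+\epsilon)/h$ is the same for all exceptional $h$. It lies within $1/h$ of the irrational number $\beta$, so only finitely many $h$ are exceptional. Van der Corput's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
Let $a,b:\Z^d\to\R$ be affine functions and let $z:\Z^d\to\R$ be a polynomial of degree at most $2$. Take all their coefficients to be independent and uniform in $[0,1)$. Put
\[
u(t)=z(t)+a(t)\lfloor b(t)\rfloor\bmod1,\qquad
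\Lambda=\{t\in\Z^d:u(t)\in[0,\tfrac12)\}.
\]
Let $g\in\ASL_d(\Z)$. Write $a\circ g=a'+a''$ and $b\circ g=b'+b''$, where $a',b'$ have coefficients in $[0,1)$ and $a'',b''$ have integer coefficients. Then
\[
u\circ g=(z\circ g+a'b'')+a'\lfloor b'\rfloor\bmod1 .
\]
Composition with $g$ is an automorphism of each torus of coefficients. So $(a',b')$ has the law of $(a,b)$, and given $(a,b)$ the coefficients of $z\circ g+a'b''$ are independent and uniform modulo $1$. Thus $\Lambda$ is invariant.

Let $s(n)=1$ if $ne_1\in\Lambda$ and $s(n)=-1$ otherwise. Let $\Sigma$ be the set of sequences $s$ obtained when $1$ and the slopes of $a$ and $b$ along $e_1$ are independent over $\Q$. Almost surely $s\in\Sigma$. We need two properties of $\Sigma$.

First, if $s\in\Sigma$, then $s(n)e(P(n))$ has mean zero for every real polynomial $P$. Indeed, Lemma \ref{lem:bracket} shows that $u(ne_1)$ is equidistributed, and that $e(ku(ne_1)+P(n))$ has mean zero for $k\ne0$. It remains to note that $s(n)$ is a step function of $u(ne_1)$ with integral zero.

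Second, the number of initial segments $(s(1),\dots,s(\ell))$ is $\ell^{O(1)}$. The integers $\lfloor b(ne_1)\rfloor$, $n\le\ell$, are determined by the position of two parameters relative to $O(\ell^2)$ lines. Once they are fixed, the segment is determined by the position of five parameters relative to $O(\ell^3)$ hyperplanes.

Now let $\Lambda'$ be a polynomial process defined by $P$ and $f$. We claim that almost surely $s(n)\one_{\Lambda'}(ne_1)$ has mean zero for all $s\in\Sigma$ simultaneously. Given $P$, the variables $\one_{\Lambda'}(ne_1)-f(P(ne_1))$ are independent, bounded and centred. Hoeffding's inequality, a union bound over initial segments and the Borel--Cantelli lemma allow us to replace $\one_{\Lambda'}(ne_1)$ by $f(P(ne_1))$. Choose trigonometric polynomials $f_j$ with $\E|f-f_j|(P(0))\le2^{-j}$. By Birkhoff's theorem, the mean of $|f-f_j|(P(ne_1))$ exists and has expectation at most $2^{-j}$, so it tends to zero almost surely as $j\to\infty$. Finally, $s(n)f_j(P(ne_1))$ has mean zero by the first property. This proves the claim.

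We have
\[
\one_{\Lambda\triangle\Lambda'}(ne_1)=\tfrac12(1+s(n))-s(n)\one_{\Lambda'}(ne_1).
\]
In any coupling this sequence has mean $1/2$ almost surely. If the coupling is translation invariant, taking expectations gives the theorem.
\end{proof}

\subsection{Remarks}

By Theorem \ref{thm:farey}(i), the Farey process has $c=0$ in \eqref{eq:M}. So it has no Poisson component at all, although it is mixing of all orders.

The construction is flexible. For $n>d$, a Haar-random lattice $L\subset\R^d\times\R^{n-d}$ and a bounded Borel window $W\subset(0,\infty)\times\R^{n-d-1}$, the set
\[
\{v/t_1:(v,t)\in L_{\rm prim},\ t\in W\}
\]
is invariant and mixing, by the same proof.

We do not classify the deterministic weighted sets $(X,p)$, so this part of Marklof's problem remains open. In particular, we do not know whether $X$ is always covered by linear and central projections of affine lattices.

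\section{Second moments and conditional intensities}\label{sec:moments}

From now on $\Lambda$ is an invariant point process. We repeatedly use the fact that a homogeneous space carries at most one invariant Radon measure, up to a scalar.

Let $\cI$ be the $\sigma$-field of translation-invariant events, and define the \emph{density}
\[
D=\E\bigl[N([0,1)^d)\mid\cI\bigr]\in[0,\infty].
\]
For $\varepsilon>0$, let $\Lambda_\varepsilon$ consist of the points of $\Lambda$ at distance more than $\varepsilon$ from all the others. Let $N_\varepsilon$ and $D_\varepsilon$ be its counting measure and density. Its law is invariant under rigid motions, and the ergodic theorem gives $N_\varepsilon(B_r)/|B_r|\to D_\varepsilon$ almost surely and boundedly as $r\to\infty$. As $\varepsilon\downarrow0$ we have $\Lambda_\varepsilon\uparrow\Lambda$ and $D_\varepsilon\uparrow D$. Therefore $\E[N(B)\mid\cI]=D|B|$ for bounded Borel sets $B$ of positive measure. The group $G$ preserves volume and normalises the translations, so $D$ is $G$-invariant.

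\begin{lemma}\label{lem:thin}
Fix $\varepsilon,K,v>0$ and let $\omega=\min(1,K/D_\varepsilon)$. Let $E_n$ be ellipsoids of volume $v$, centred at $0$, whose shortest axes tend to zero. Then
\[
\limsup_{n\to\infty}\E\bigl[\omega^2N_\varepsilon(E_n)^2\bigr]\le vK+2^dv^2K^2 .
\]
\end{lemma}

\begin{proof}
The variable $\omega$ is unchanged by rigid motions. Hence there is a rotation-invariant measure $\nu$ such that
\[
\E\bigl[\omega^2\,\#\{(x,x')\in\Lambda_\varepsilon^2:x\ne x',\ x\in U,\ x'-x\in A\}\bigr]=|U|\,\nu(A)
\]
for Borel sets $U$ and $A$. Because $\Lambda_\varepsilon$ is separated, $\nu(B_r)/|B_r|$ is bounded for $r>0$. By bounded convergence it tends to $\E[\omega^2D_\varepsilon^2]\le K^2$ as $r\to\infty$.

Let $\psi_n$ be the average of $\one_{2E_n}$ over rotations. It is a non-increasing radial function, so its level sets $A_{n,a}=\{\psi_n>a\}$ are balls about $0$, and
\[
\nu(2E_n)=\int_0^1\nu(A_{n,a})\,da,\qquad \int_0^1|A_{n,a}|\,da=2^dv .
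\]
For fixed $r$, the balls of radius at most $r$ contribute at most $|2E_n\cap B_r|$ to the second integral, and this tends to zero. Hence $\limsup_n\nu(2E_n)\le2^dvK^2$. Since $E_n-E_n=2E_n$, we have
\[
\E[\omega^2N_\varepsilon(E_n)^2]\le v\,\E[\omega^2D_\varepsilon]+v\,\nu(2E_n),
\]
and $\omega^2D_\varepsilon\le K$.
\end{proof}

\begin{proposition}\label{prop:moments}
Almost surely $D<\infty$. Suppose that $D$ is bounded, and put $\lambda=\E D$ and $\kappa=\E D^2$. Then for bounded, compactly supported real functions $f,f'$,
\begin{equation}\label{eq:pair}
\E[N(f)N(f')]=\lambda\int ff'+\kappa\int f\int f',\qquad
\E[D\,N(f)]=\kappa\int f .
\end{equation}
\end{proposition}

\begin{proof}
Let $B$ be the ball of volume $v$ about $0$. By invariance, $N(E_n)$ has the law of $N(B)$. Take $v=1/K$, so that $\E[\omega N_\varepsilon(E_n)]=\E\min(D_\varepsilon/K,1)$. Lemma \ref{lem:thin} and the Cauchy--Schwarz inequality give
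\[
\PP(N(B)>0)\ge\frac{(\E\min(D_\varepsilon/K,1))^2}{1+2^d}.
\]
Letting $\varepsilon\to0$, we find that the left side is at least $\PP(D=\infty)^2/(1+2^d)$. As $K\to\infty$ the left side tends to $\PP(0\in\Lambda)=0$. Thus $D<\infty$ almost surely.

Suppose now that $D\le K$, so that $\omega=1$, and let $v$ be arbitrary. The probability that $N(E_n)\ne N_\varepsilon(E_n)$ is at most $v\,\E(D-D_\varepsilon)$. So for every $A>0$, Lemma \ref{lem:thin} gives
\[
\E\min(N(B)^2,A)\le vK+2^dv^2K^2+Av\,\E(D-D_\varepsilon).
\]
Letting $\varepsilon\to0$ and then $A\to\infty$ shows that $\E N(B)^2<\infty$. Hence $\alpha_2$ is an invariant Radon measure on pairs of distinct points. As $d\ge2$, the group $G$ is transitive on such pairs, and the first formula in \eqref{eq:pair} holds with some constant $\kappa$.

This formula shows that $N(B_r)/|B_r|$ is Cauchy in $L^2$ as $r\to\infty$. Its limit is $D$, by the ergodic theorem. Passing to the limit gives the second formula and $\kappa=\E D^2$.
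\end{proof}

When $D$ is bounded, we set $Z(f)=N(f)-D\int f$. Then \eqref{eq:pair} yields
\begin{equation}\label{eq:iso}
\E Z(f)^2=\lambda\|f\|_2^2 .
\end{equation}

Write points as $x=(w,y)\in\R^{d-1}\times\R$, and call $y$ the \emph{height} of $x$. Define the past at height $t$ and the remote past by
\[
\cF_t=\sigma(\Lambda\cap\{y\le t\}),\qquad \cP=\bigcap_{t\in\R}\cF_t\subset\cT .
\]
Conditioning on an event $\{k\le D<k+1\}$ of positive probability gives an invariant process with bounded density. Apply \eqref{eq:iso} under each of these conditional laws, to cubes $U_n\subset\{y\le-n\}$ of side $n$. We see that $N(U_n)/|U_n|\to D$ in probability under the original law, so $D$ is $\cP$-measurable. Statements about conditional laws given $\cP$ or $\cT$ can therefore be proved on each event separately.

\medskip
\noindent\textbf{Reduction.} Until the end of Section \ref{sec:independence}, we assume that $D$ is bounded.
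\medskip

Let $H_+=\{y>0\}$, and let $S\subset G$ be the group of maps
\[
(w,y)\longmapsto\bigl(s^{-1/(d-1)}w+a+yb,\ sy\bigr),\qquad s>0,\quad a,b\in\R^{d-1}.
\]
It preserves $\cF_0$ and $\cP$, and acts transitively on $H_+$. For bounded functions $f,f'$ with compact support in $H_+$, put
\[
C(f,f')=\E\bigl[\,\E[Z(f)\mid\cF_0]\;\E[Z(f')\mid\cF_0]\,\bigr].
\]
By \eqref{eq:iso},
\begin{equation}\label{eq:Cbound}
|C(f,f')|\le\lambda\|f\|_2\|f'\|_2 .
\end{equation}

\begin{lemma}\label{lem:tau}
There is a symmetric, $S$-invariant, non-negative Radon measure $\tau$ on $H_+\times H_+$, carried by $\{y=y'\}$, such that
\[
C(f,f')=\int f(x)f'(x')\,d\tau(x,x').
\]
Its image under the map
\[
(x,x')\longmapsto\bigl(x,\ y^{1/(d-1)}|w-w'|\bigr)
\]
is $\Leb\otimes\rho$, where $\rho$ is a finite measure on $[0,\infty)$.
\end{lemma}

\begin{proof}
Let $M_0$ be the restriction of $\E[N\mid\cF_0]$ to $H_+$, and let $\mu=\E[M_0\otimes M_0]$. This is a symmetric, $S$-invariant Radon measure. Since $D$ is $\cF_0$-measurable, \eqref{eq:pair} gives
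\[
C(f,f')=\int f(x)f'(x')\,d\mu-\kappa\int f\int f' .
\]

On the set $\{y\ne y'\}$, use the coordinates $(a,b,y,y')$ defined by $w=a+yb$ and $w'=a+y'b$. The elements of $S$ with $s=1$ act by all translations of $(a,b)$. So on this set $\mu$ is the product of $dw\,dw'$ and a measure in $(y,y')$. In particular, it is unchanged when $w$ alone is translated.

Suppose that the supports of $f$ and $f'$ have disjoint sets of heights. Then $C(f,f')$ is unchanged if we replace $f$ by the average of $n$ horizontal translates with disjoint supports. This average has norm $\|f\|_2/\sqrt n$, so $C(f,f')=0$ by \eqref{eq:Cbound}. Hence $\mu=\kappa\Leb\otimes\Leb$ on $\{y\ne y'\}$. The first assertion follows, with $\tau$ the restriction of $\mu$ to $\{y=y'\}$.

Let $I\subset(0,\infty)$ be a compact interval and let $Q_\ell=[0,\ell)^{d-1}$. For integers $\ell>2R>0$, horizontal invariance and \eqref{eq:Cbound} give
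\[
(\ell-2R)^{d-1}\,\tau\{x\in Q_1\times I,\ |w-w'|\le R\}\le\tau\bigl((Q_\ell\times I)^2\bigr)\le\lambda\,\ell^{d-1}|I| .
\]
Letting $\ell\to\infty$ and then $R\to\infty$, we see that the first marginal of $\tau$ is locally finite.

The function $r=y^{1/(d-1)}|w-w'|$ is $S$-invariant on $\{y=y'\}$. So for each Borel set $J\subset[0,\infty)$, the measure $B\mapsto\tau\{x\in B,\ r\in J\}$ is an $S$-invariant Radon measure on $H_+$. It equals $\rho(J)\Leb$ for some finite $\rho(J)$, and this defines $\rho$.
\end{proof}

We can now compare predictions made from different distances. For the moment we write $M=\E[N\mid\cP]$. We shall see in Section \ref{sec:tail} that $\cP=\cT$.

\begin{proposition}\label{prop:predict}
For each $t\in\R$, almost surely $\E[N\mid\cF_t]=M$ on $\{y>t\}$. Moreover, $\E[M\otimes M]=\kappa\Leb\otimes\Leb$ off the diagonal of $\R^d\times\R^d$.
\end{proposition}

\begin{proof}
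Let $\theta$ be the total mass of $\rho$, and let $f$ be a Lipschitz function with compact support $F\subset H_+$. Both marginals of $\tau$ equal $\theta\Leb$, so
\begin{equation}\label{eq:defect}
C(f,f)=\theta\|f\|_2^2-\Delta(f),\qquad
\Delta(f)=\frac12\int(f(x)-f(x'))^2\,d\tau\ge0 .
\end{equation}
For $s>0$ let $f_s(w,y)=f(w,y-s)$. Its support lies above height $s$. By the symmetry of $\tau$ and Lemma \ref{lem:tau},
\begin{align*}
\Delta(f_s)&\le\int\one_{F+se_d}(x)\,(f_s(x)-f_s(x'))^2\,d\tau\\
&\le|F|\int_{[0,\infty)}\min\bigl(\operatorname{Lip}(f)\,r\,s^{-1/(d-1)},\ 2\|f\|_\infty\bigr)^2\,d\rho(r).
\end{align*}
This tends to zero as $s\to\infty$, because $\rho$ is finite. Hence $C(f_s,f_s)\to\theta\|f\|_2^2$.

On the other hand, stationarity gives $C(f_s,f_s)=\|\E[Z(f)\mid\cF_{-s}]\|_{L^2}^2$. By reverse martingale convergence, this tends to $\|\E[Z(f)\mid\cP]\|_{L^2}^2$. Since $\cP\subset\cF_0$, we obtain
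\[
\theta\|f\|_2^2=\|\E[Z(f)\mid\cP]\|_{L^2}^2\le\|\E[Z(f)\mid\cF_0]\|_{L^2}^2=\theta\|f\|_2^2-\Delta(f).
\]
So $\Delta(f)=0$ and the two conditional expectations coincide. As $D$ is $\cP$-measurable, this means that $\E[N(f)\mid\cF_0]=M(f)$.

Letting $f$ run through a countable determining family, we find that $M_0=M$ on $H_+$ and that $\tau$ is carried by the diagonal. This proves the first assertion for $t=0$, and the second on $H_+\times H_+$. Vertical translations preserve $\cP$, and give both assertions in general.
\end{proof}

\begin{lemma}\label{lem:shape}
Almost surely $M$ has the form \eqref{eq:M}, and distinct points of $X$ have distinct heights.
\end{lemma}

\begin{proof}
The measure $M$ is locally finite because $\E M=\lambda\Leb$. Its atoms have mass at most $1$ because it is an average of counting measures of sets. By Proposition \ref{prop:predict}, almost surely $M\otimes M$ gives no mass to $\{y=y',\ w\ne w'\}$. So distinct atoms have distinct heights.

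Let $M'$ be the non-atomic part of $M$. The measure $\E[M'\otimes M']$ gives no mass to the diagonal, so it is at most $\kappa\Leb\otimes\Leb$. It is symmetric, and it is invariant under $S$ and under translations, since these preserve $\cP$. The group they generate is transitive on $\{y<y'\}$. Hence $\E[M'\otimes M']$ is a constant multiple of $\Leb\otimes\Leb$. It follows that
\[
\E\Bigl(\frac{M'(B)}{|B|}-\frac{M'(B')}{|B'|}\Bigr)^2=0
\]
for all boxes $B,B'$. Thus $M'=c\Leb$ for a random variable $c$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Conditional independence}\label{sec:independence}

\begin{proposition}\label{prop:laplace}
Let $f\ge0$ be continuous with compact support, and let $u=1-e^{-f}$. Then almost surely
\begin{equation}\label{eq:laplace}
\E[e^{-N(f)}\mid\cP]=\exp\Bigl(-c\int u\Bigr)\prod_{x\in X}\bigl(1-p(x)u(x)\bigr).
\end{equation}
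\end{proposition}

\begin{proof}
For $0<\delta<1$, cut $\R^d$ into the slabs $\{(j-1)\delta<y\le j\delta\}$. Only $O(1/\delta)$ of them meet the support of $f$. Let $u_j$ be the restriction of $u$ to the $j$th slab, and put
\[
Y_j=\prod_{x\in\Lambda}(1-u_j(x)),\qquad a_j=\max(1-M(u_j),0),\qquad b_j=\E[Y_j\mid\cF_{(j-1)\delta}].
\]
All three variables lie in $[0,1]$, and $e^{-N(f)}=\prod_jY_j$.

The difference $Y_j-(1-N(u_j))$ is non-negative, and at most the number of pairs of points of $\Lambda$ at which $u_j\ne0$. By \eqref{eq:pair}, its expectation is $O(\delta^2)$. Proposition \ref{prop:predict} gives $\E[N(u_j)\mid\cF_{(j-1)\delta}]=M(u_j)$. Since $b_j\ge0$, we deduce that
\[
\E|b_j-a_j|\le\E|b_j-1+M(u_j)|=O(\delta^2).
\]
Now write
\[
\prod_jY_j-\prod_ja_j=\sum_j\Bigl(\prod_{i<j}Y_i\Bigr)(Y_j-a_j)\Bigl(\prod_{i>j}a_i\Bigr).
\]
Every $a_i$ is $\cP$-measurable. So both products in the $j$th term are $\cF_{(j-1)\delta}$-measurable, and $Y_j$ may be replaced by $b_j$ when we condition on $\cP$. Therefore
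\[
\E\Bigl|\,\E[e^{-N(f)}\mid\cP]-\prod_ja_j\Bigr|=O(\delta).
\]

Let $m$ be the image of the finite measure $u\,dM$ under the height map. By Lemma \ref{lem:shape}, its atoms have masses $p(x)u(x)<1$, and its non-atomic part has total mass $c\int u$. Thus
\[
\prod_ja_j=\prod_j\max\bigl(1-m(((j-1)\delta,j\delta]),\,0\bigr)
\]
converges to the right side of \eqref{eq:laplace} as $\delta\to0$. To see this, separate off the finitely many intervals containing an atom larger than a given small number, and use $\log(1-z)=-z+O(z^2)$ on the others.
\end{proof}

The right side of \eqref{eq:laplace} is the Laplace functional of the process described in Theorem \ref{thm:main}(ii). Countably many functions $f$ determine a law, so this process is the conditional law of $\Lambda$ given $\cP$. By the reduction in Section \ref{sec:moments}, this conclusion and Lemma \ref{lem:shape} hold whether or not $D$ is bounded.

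\subsection{Identifying the tail}\label{sec:tail}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given $\cP$, the restrictions of $\Lambda$ to disjoint annuli are independent. By Kolmogorov's zero--one law, $\PP(A\mid\cP)\in\{0,1\}$ almost surely for each $A\in\cT$. So $A$ agrees with an event of $\cP$ up to a null set, and $\cT=\cP$. The group $G$ preserves $\cT$, which makes $M=\E[N\mid\cT]$ equivariant. Together with Lemma \ref{lem:shape} and Proposition \ref{prop:laplace}, this proves (i) and (ii).

We have shown that $\cT\subset\cF_t$ for every $t$. Applying a rotation gives $\cT\subset\sigma(\Lambda\cap H)$ for every half-space $H$, so $M$ is a function of $\Lambda\cap H$. By (ii), the law of $\Lambda\cap H$ given $M$ depends only on $M|_H$. Hence $M$ and $\Lambda\cap H$ are conditionally independent given $M|_H$. Since the first is a function of the second, $M$ is conditionally independent of itself given $M|_H$. It is therefore a function of $M|_H$, which proves (iii).
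\end{proof}

\subsection{Deducing the Poisson criteria}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(i) A Poisson process has trivial tail by Kolmogorov's law. Conversely, if $\cT$ is trivial then $M$ is non-random and translation invariant. So $X$ is empty and $c$ is constant.

(ii) By ergodicity, $c$ is constant and the event $\{X\ne\emptyset\}$ has probability $0$ or $1$. As $\Lambda$ is not Poisson, the probability is $1$. For a small enough $\delta>0$, the locally finite set $\mathcal S=\{x\in X:p(x)\ge\delta\}$ is non-empty with positive probability, and hence almost surely. Being stationary, it is infinite. The assertions now follow from Theorem \ref{thm:main} and the Borel--Cantelli lemma.

(iii) Let $\Pi$ be a Poisson process of intensity $C$. For a bounded box $B$ and a Borel set $\mathcal A$ of configurations in $B$, the hypothesis gives
\begin{equation}\label{eq:dom}
\begin{split}
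\PP(\Lambda\cap B\in\mathcal A)
&\le\sum_{k\ge0}\frac1{k!}\,\alpha_k\bigl\{(x_1,\dots,x_k)\in B^k:\{x_1,\dots,x_k\}\in\mathcal A\bigr\}\\
&\le e^{C|B|}\,\PP(\Pi\cap B\in\mathcal A).
\end{split}
\end{equation}

Suppose that $X\ne\emptyset$ with positive probability, and let $U=(0,1]^d$. Let $\xi$ be an atom of $M$ in $U$ of largest mass, with ties broken lexicographically. If there is no atom in $U$, let $\xi$ be the centre of $U$. Then
\[
2\eta:=\PP(\xi\in\Lambda)=\E\,M(\{\xi\})>0 .
\]
Choose $\delta>0$ so small that $q=C|B_\delta|$ satisfies $2e^Cq^{\eta/2}<1$. The point $\xi$ is $\cF_0$-measurable. So there are $R>0$ and a Borel function $\xi'$ of the configuration in $[-R,R]^{d-1}\times[-R,0]$ such that $\PP(|\xi-\xi'|\ge\delta)<\eta$.

Call $U$ \emph{successful} if the configuration meets $U\cap(\xi'+B_\delta)$, and define success for the integer translates of $U$ by translating this rule. For $\Lambda$, each cube is successful with probability at least $\eta$. Consider the $n=\ell^d$ cubes that tile $(0,\ell]^d$, and let $\mathcal A$ be the event that at least $\eta n/2$ of them are successful. It depends only on the configuration in $B=[-R,\ell+R]^d$, and for $\Lambda$ it has probability at least $\eta/2$.

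For $\Pi$, any $k$ given cubes are all successful with probability at most $q^k$. Indeed, choose one of greatest height and condition on the points of $\Pi$ outside it. This fixes its target ball and the outcomes for the other $k-1$ cubes, so the bound follows by induction. Hence $\mathcal A$ has probability at most $2^nq^{\eta n/2}$ for $\Pi$, and \eqref{eq:dom} gives
\[
\frac\eta2\le e^{C(\ell+2R)^d}\,\bigl(2q^{\eta/2}\bigr)^{\ell^d}.
\]
The right side tends to zero as $\ell\to\infty$, which is a contradiction. So $X$ is almost surely empty, and $\Lambda$ is Poisson of intensity $c$ conditionally on $\cT$.
\end{proof}

\begin{thebibliography}{RSW24}

\bibitem[Ath14]{Ath}
J.~S. Athreya.
\newblock Random affine lattices.
\newblock arXiv:1409.6355, 2014.

\bibitem[BL07]{BL}
V.~Bergelson and A.~Leibman.
\newblock Distribution of values of bounded generalized polynomials.
\newblock {\em Acta Math.}, 198:155--230, 2007.

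\bibitem[DV08]{DVJ}
D.~J. Daley and D.~Vere-Jones.
\newblock {\em An introduction to the theory of point processes, Vol.~II}.
\newblock Springer, New York, second edition, 2008.

\bibitem[FM26]{FM}
M.~Fr\k{a}czyk and S.~Machado.
\newblock $\mathrm{ASL}_n(\mathbb Z)$ invariant random subsets of $\mathbb Z^n$.
\newblock arXiv:2605.16921, 2026.

\bibitem[HM79]{HM}
R.~E. Howe and C.~C. Moore.
\newblock Asymptotic properties of unitary representations.
\newblock {\em J. Funct. Anal.}, 32:72--96, 1979.

\bibitem[Jac75]{Jac}
J.~Jacod.
\newblock Multivariate point processes: predictable projection, Radon--Nikodym derivatives, representation of martingales.
\newblock {\em Z. Wahrscheinlichkeitstheorie verw. Gebiete}, 31:235--253, 1975.

\bibitem[Kal77]{Kal}
O.~Kallenberg.
\newblock A counterexample to R.~Davidson's conjecture on line processes.
\newblock {\em Math. Proc. Cambridge Philos. Soc.}, 82:301--307, 1977.

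\bibitem[Mar13]{Mar}
J.~Marklof.
\newblock Fine-scale statistics for the multidimensional Farey sequence.
\newblock In {\em Limit theorems in probability, statistics and number theory}, pages 49--57. Springer, Heidelberg, 2013.

\bibitem[MS10]{MS10}
J.~Marklof and A.~Str\"ombergsson.
\newblock The distribution of free path lengths in the periodic Lorentz gas and related lattice point problems.
\newblock {\em Ann. of Math. (2)}, 172:1949--2033, 2010.

\bibitem[MS14]{MS14}
J.~Marklof and A.~Str\"ombergsson.
\newblock Free path lengths in quasicrystals.
\newblock {\em Comm. Math. Phys.}, 330:723--755, 2014.

\bibitem[Moz92]{Moz}
S.~Mozes.
\newblock Mixing of all orders of Lie groups actions.
\newblock {\em Invent. Math.}, 107:235--241, 1992. Erratum: 119:399, 1995.

\bibitem[Pap74]{Pap}
F.~Papangelou.
\newblock The conditional intensity of general point processes and an application to line processes.
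\newblock {\em Z. Wahrscheinlichkeitstheorie verw. Gebiete}, 28:207--226, 1974.

\bibitem[RSW24]{RSW}
R.~R\"uhr, Y.~Smilansky, and B.~Weiss.
\newblock Classification and statistics of cut-and-project sets.
\newblock {\em J. Eur. Math. Soc.}, 26:3575--3638, 2024.

\bibitem[Sie45]{Sie}
C.~L. Siegel.
\newblock A mean value theorem in geometry of numbers.
\newblock {\em Ann. of Math. (2)}, 46:340--347, 1945.

\bibitem[Vee98]{Vee}
W.~A. Veech.
\newblock Siegel measures.
\newblock {\em Ann. of Math. (2)}, 148:895--944, 1998.

\bibitem[Wat64]{Wat}
S.~Watanabe.
\newblock On discontinuous additive functionals and L\'evy measures of a Markov process.
\newblock {\em Japan. J. Math.}, 34:53--70, 1964.

\end{thebibliography}

\end{document}
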